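\documentclass[11pt,a4paper]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\E}{\mathbf{E}}
\newcommand{\GF}{\mathrm{GF}}
\newcommand{\est}{\mathrm{est}}
\newcommand{\Lo}{\mathrm{Lo}}
\newcommand{\Hi}{\mathrm{Hi}}

\begin{document}

\title{Deterministic Selection in Read-Only Memory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study deterministic comparison-based algorithms that select the $k$-th
smallest of $n$ elements from a read-only array with random access.
We show that $O(1)$ words of work-space suffice for a running time of
$O(n\log^9 n)$. The best previous bound, due to Munro and Raman, was
$O(n^{1+\varepsilon})$. We also show that every deterministic algorithm with
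$S$ bits of work-space needs $\Omega(n\log n/\log S)$ comparisons to find the
median. This improves Chan's bound of $\Omega(n\log(\log n/\log S))$ and
answers his question whether random access can reduce the term
$n\log n/\log S$ that is needed with sequential access. The new lower bound is
tight for $\log^3 n\le S\le n^{1/\log^* n}$.
\end{abstract}

\section{Introduction}

The $k$-th smallest of $n$ elements can be found deterministically in linear
time~\cite{BFPRT}. The textbook algorithm, however, keeps rearranging its
input. This is not possible when the data is shared with other processes, sits
on a protected medium, or is not stored at all but recomputed on demand.
If there is no room for a copy either, we must read the same elements again
and again. How often this is necessary is one of the oldest questions about
computing with little memory. It goes back to Munro and Paterson~\cite{MP}.

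For randomized algorithms the answer is known: with $S$ bits of work-space, the
median takes $\Theta(n\log\log_S n)$ expected time~\cite{Chan}. For
deterministic algorithms there have been two gaps. No algorithm with constant
work-space was known to run in $n\log^{O(1)}n$ time, and no time-space lower
bound was known beyond the one for randomized algorithms.

We address both. First, we construct a balanced decomposition of the array
that can be stored in $O(1)$ words (Section~\ref{sec:decomp}). We use it to
select in $O(n\log^9 n)$ time with constant work-space
(Section~\ref{sec:select}).

Second, we prove that the median requires $\Omega(n\log n/\log S)$
comparisons, however the algorithm chooses the elements that it compares
(Section~\ref{sec:lower}). Thus, a factor that is polynomial in $\log n$
cannot be avoided with constant work-space. Moreover, the deterministic
complexity of the median is $\Theta(n\log n/\log S)$ whenever
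$\log^3 n\le S\le n^{1/\log^* n}$. In this range, the cost per element is
exponentially larger than with randomization.

Our algorithm takes the aim of avoiding a stack from the work of Asano et al.\ on simple
polygons~\cite{Asano}. They replace a stack by a stateless traversal, which
remembers only its current position and finds each step by consulting the
input anew. The pieces on which it runs are never written down. They also
build a balanced decomposition in rounds, by evaluating all candidate cuts and
keeping the best one. We use similar devices in an unordered array. There
is no geometry to supply the cuts or to guide the traversal, so we obtain both
from a small algebraic family of functions. The lower bound needs a separate
argument.

\paragraph{Model Assumptions.}
The input is a read-only array of $n$ elements from a totally ordered set.
The only operation on the elements is to compare two of them, given their
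positions. Ties are broken by position, so the elements are distinct.
The \emph{median} is the element of rank $\lceil n/2\rceil$.
A \emph{word} has $\Theta(\log n)$ bits. Comparisons, as well as arithmetic
and bitwise operations on words, take constant time. \emph{Constant
work-space} means $O(1)$ words. Logarithms are to base $2$, and $n$ is
sufficiently large.

The lower bound holds in the stronger model of \emph{comparison branching
programs}. A program with space $S$ has at most $2^S$ states, one of which is
the start state. Each state either halts and outputs a position, or it
compares the elements in two specified positions and moves to one of two
specified states. Only comparisons are counted. An algorithm with $S\ge\log n$
bits of work-space yields a program with space $O(S)$, whose states are the
configurations of the algorithm.

\paragraph{Related Work.}
Munro and Paterson~\cite{MP} considered algorithms that read the input in
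sequential passes and store $s$ elements. They showed that
$\Omega(\log n/\log s)$ passes are necessary, and that $O(\log n/\log s)$
passes suffice if $s=\Omega(\log^2 n)$. Frederickson~\cite{Fred} reduced the
running time of their method. After a refinement by Elmasry et al.~\cite{EJKS},
the best bound is
\begin{equation}\label{eq:known}
O\bigl(n\log^*(n/S)+n\log n/\log S\bigr)
\quad\text{time with $O(S)$ bits, for $\log^3 n\le S\le n$.}
\end{equation}

For smaller work-space, Munro and Raman~\cite{MR} achieved
$O(n^{1+\varepsilon})$ time with $O(1/\varepsilon)$ words, for every fixed
$\varepsilon>0$. Raman and Ramnath~\cite{RR} achieved $O(sn^{1+1/s}\log n)$
time with $O(s)$ words, for $s\le\log n$. This is $n\log^{O(1)}n$ only when
$s=\Omega(\log n/\log\log n)$. If the elements are integers from
$\{1,\dots,U\}$, then $O(n\log n\log\log U)$ time is possible with constant
work-space, as shown by Chan, Munro, and Raman~\cite{CMR}. Their algorithm
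inspects the bits of the elements.

Chan~\cite{Chan} proved the lower bound $\Omega(n\log\log_S n)$ for randomized
comparison branching programs. For deterministic algorithms that work in
sequential passes, he proved the bound
$\Omega(n\log^*(n/s)+n\log n/\log s)$, and he asked whether it remains true
with random access. Elmasry et al.~\cite{EJKS} showed that the first term does
not, since $O(n)$ bits allow linear time. The question remained open for the
second term, which dominates whenever $s\le n^{1/\log^* n}$. Beame, Liew, and
P\v{a}tra\c{s}cu~\cite{BLP} obtained the bound $\Omega(n\log\log_S n)$ without
the restriction to comparisons, for algorithms whose access pattern does not
depend on the input.

\section{Preliminaries}

We collect three standard tools.

\paragraph{Filters.}
Following Munro and Paterson~\cite{MP}, we maintain two \emph{filters}, which
are input elements or $\pm\infty$. An element is \emph{active} if it lies
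strictly between them, and the element that we seek is always active. We write
$A$ for the set of active elements and $m=|A|$. The set $A$ is not stored, but
membership in it can be tested in constant time.

Let $d=\lceil\log n\rceil$. We pad the array to length $2^d<2n$ with positions
that are never active, and we regard positions as strings of $d$ bits. Bit
strings are added coordinatewise modulo $2$.

\paragraph{Finite Fields.}
The elements of $\GF(2^\ell)$ are represented by strings of $\ell$ bits. For
$\ell\le d$, we can find an irreducible polynomial by trial division in
$O(4^\ell\ell)$ time. After that, a multiplication takes $O(\ell)$ time. For a
bit string $z=z_0z_1\cdots$ of length at most $d$ and $\alpha\in\GF(2^\ell)$,
let $z(\alpha)=\sum_i z_i\alpha^i$. Horner's rule computes this value in
$O(d\ell)$ time. All of this needs only constant work-space. The next
observation underlies the small-bias sets of Alon et al.~\cite{AGHP}. It holds
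because a nonzero polynomial of degree less than $d$ has fewer than $d$ roots.

\begin{proposition}\label{prop:field}
Let $z$ be a nonzero bit string of length at most $d$, and let $\alpha,\beta$
be independent and uniform in $\GF(2^\ell)$. Then
$\Pr[z(\alpha)=0]\le d/2^\ell$. Conditioned on $z(\alpha)\neq0$, the product
$\beta z(\alpha)$ is uniform in $\GF(2^\ell)$.\qed
\end{proposition}

\paragraph{Tail Bounds.}
Suppose that at most $R$ random bits are revealed one by one, and that each is
$1$ with probability at most $\mu/R$, given the past. For $0<\eta\le1$, the
\emph{Chernoff bound} says that their sum reaches $(1+\eta)\mu$ with
probability at most $\exp(-\eta^2\mu/3)$. By \emph{Azuma's inequality}, a
martingale with at most $m$ steps, each of absolute value at most $2$, ends
more than $m^{2/3}$ away from its start with probability at most
$2\exp(-m^{1/3}/8)$.

\section{Decomposing the Array}\label{sec:decomp}

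The algorithm in the next section takes samples of the active elements.
These elements may be rare, and they may be clustered in any way. We therefore
begin by partitioning the positions into roughly $m$ \emph{cells} of equal
size, among which $A$ is spread fairly evenly.

Let $w=\lceil(\log d)/2\rceil$ and $q=2^w$, so that $\sqrt d\le q<2\sqrt d$.
Let $u=\lfloor\log_q m\rfloor$ and $M=q^u$. Then $m/q<M\le m$ and $uw\le d$.
We split the first $uw$ bits of a position into blocks $s_1,\dots,s_u$ of $w$
bits. Let $z^{(j)}$ be the part of the position that follows $s_j$, and let
$z^{(0)}$ be the whole position. Thus, $z^{(j-1)}$ is the concatenation of
$s_j$ and $z^{(j)}$.

A \emph{cut} is given by two elements $\alpha,\beta\in\GF(q^5)$. It is the
function $g$ that maps a bit string $z$ to the first $w$ bits of
$\beta z(\alpha)$. Note that $g(z+z')=g(z)+g(z')$. We choose cuts
$g_1,\dots,g_u$ in $u$ rounds, and for each position we set
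\[
y_j=s_j+g_j(z^{(j)}).
\]
The \emph{$j$-cell} of the position is named by the tuple $(y_1,\dots,y_j)$.
The final cells are the $u$-cells.

From $(y_1,\dots,y_j,z^{(j)})$ we can compute $s_j=y_j+g_j(z^{(j)})$, hence
$z^{(j-1)}$, and so on down to $z^{(0)}$. These tuples are therefore in
bijection with the positions, and the conversion takes $O(u\cdot dw)=O(d^2)$
time. To list a $j$-cell, we let $z^{(j)}$ run through all its values.

Let $C_j$ be the number of ordered pairs of distinct active elements that
share a $j$-cell. We can compute $C_j$ in $O(nd^2)$ time by listing the
$j$-cells one after another and counting the active elements in each. In round
$j$, we try all $q^{10}=O(d^5)$ cuts, and we keep one that minimizes $C_j$.

To bound this minimum, choose $g_j$ at random and consider two distinct
positions in the same $(j-1)$-cell. Let $(s,z)$ and $(s',z')$ be their values
of $(s_j,z^{(j)})$. By the bijection, $(s,z)\ne(s',z')$. If $z=z'$, the two
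positions get different values of $y_j$. Otherwise, they get the same value
only if $g_j(z+z')=s+s'$. By Proposition~\ref{prop:field}, this has
probability at most $1/q+d/q^5\le(1+1/d)/q$. Hence, the best cut gives
$C_j\le(1+1/d)C_{j-1}/q$. Since $C_0\le m^2$ and $u\le d$, we get
$C_u\le 3m^2/M$. If $m_c$ denotes the number of active elements in the final
cell $c$, then $\sum_c m_c^2=C_u+m\le4m^2/M$.

The $u$ rounds take $O(d\cdot d^5\cdot nd^2)$ time, and all chosen cuts
together occupy $10uw\le10d$ bits. This proves the following.

\begin{theorem}\label{thm:decomp}
Given the filters, we can compute in $O(nd^8)$ time and constant work-space a
description, in $O(1)$ words, of a partition of the positions into $M$ cells
of equal size. Here, $M$ is a power of two with $m/(2\sqrt d)<M\le m$, and
\[
\sum_c m_c^2\le 4m^2/M.
\]
Any cell can be listed in $O(d^2)$ time per position and constant
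work-space.\qed
\end{theorem}

\section{Selecting with Constant Work-Space}\label{sec:select}

A \emph{splitter} is an active element with at least $m/16$ active elements on
either side of it in the sorted order. Our task is to find one, and we assume
for now that $m\ge 8d$. Earlier algorithms combine splitters or samples of
subarrays, and they keep a partial result for every level of a recursion. We
keep a single candidate. We test it against larger and larger samples, and we
forget it as soon as it fails. The difficulty is to ensure, for every input,
that few candidates fail late.

\paragraph{Samples.}
Compute the cells of Theorem~\ref{thm:decomp}, and identify them with the
strings of $\log M$ bits. For $\alpha,\beta\in\GF(2^\ell)$, let
$v_{\alpha\beta}$ be the string of $\log M$ bits whose bit number
$i=0,1,\dots$ is the first bit of $\beta\alpha^i$. The \emph{sample} of
\emph{level} $\ell$ with \emph{anchor} $c$ consists of the $4^\ell$ cells
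$c+v_{\alpha\beta}$, counted with multiplicity. For $B\subseteq A$, let
$f_B(c)$ be $M/m$ times the number of elements of $B$ in the cell $c$. We
estimate $|B|/m$ by
\[
\est_\ell(c,B)=4^{-\ell}\sum_{\alpha,\beta}f_B(c+v_{\alpha\beta}).
\]
This is the familiar method of sampling the neighbors of a vertex in an
expander, see~\cite{GW}. The decomposition makes the error small relative to
$m$, even if $m$ is much smaller than $n$.

\begin{proposition}\label{prop:var}
For every $B\subseteq A$ and a uniformly random anchor $c$, we have
\[
\E\bigl[(\est_\ell(c,B)-|B|/m)^2\bigr]\le 4d^2/4^\ell .
\]
\end{proposition}
\begin{proof}
Write $f_B=\sum_\xi\hat f(\xi)\chi_\xi$, where
$\chi_\xi(c)=(-1)^{\langle\xi,c\rangle}$. Then $\hat f(0)=|B|/m$. By
Parseval's identity and Theorem~\ref{thm:decomp},
$\sum_\xi\hat f(\xi)^2=\E[f_B(c)^2]\le4$. We have
$\est_\ell(c,B)=\sum_\xi\lambda_\xi\hat f(\xi)\chi_\xi(c)$, where
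$\lambda_\xi$ is the average of $\chi_\xi(v_{\alpha\beta})$ over $\alpha$ and
$\beta$. In particular, $\lambda_0=1$. Modulo $2$, the inner product
$\langle\xi,v_{\alpha\beta}\rangle$ is the first bit of $\beta\xi(\alpha)$. So
Proposition~\ref{prop:field} gives $0\le\lambda_\xi\le d/2^\ell$ for
$\xi\ne0$. The expectation in the claim equals
$\sum_{\xi\neq0}\lambda_\xi^2\hat f(\xi)^2\le4d^2/4^\ell$.
\end{proof}

\paragraph{Tests.}
The \emph{candidates} are the active elements, numbered $0,\dots,m-1$ in array
order. Candidate number $i$ has the anchor $i\bmod M$. Thus, each anchor
belongs to at most $2m/M$ candidates. For $0\le\ell\le d$, set
\[
a=\Bigl\lfloor\frac m{8d}\Bigr\rfloor,\qquad
\rho_\ell=(2d-\ell)a,\qquad \varepsilon=\frac a{2m}.
\]
Then $m/16\le\rho_\ell\le m/4$ and $\varepsilon\ge1/(32d)$. A candidate $x$
with anchor $c$ \emph{passes} the test of level $\ell\ge1$ if both
$\est_\ell(c,\{y\in A: y\le x\})$ and $\est_\ell(c,\{y\in A:y\ge x\})$ are at
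least
\[
\rho_\ell/m+\varepsilon=\rho_{\ell-1}/m-\varepsilon .
\]
To perform the test, we list the cells of the sample and maintain two integer
counters. A cell has $O(n\sqrt d/m)$ positions, and $v_{\alpha\beta}$ can be
computed in $O(d^2)$ time. So the test takes $O(4^\ell d^{5/2}n/m)$ time,
including the construction of the field, and constant work-space.

Let $\Lo_\ell$ and $\Hi_\ell$ be the sets of the $\rho_\ell$ smallest and the
$\rho_\ell$ largest active elements. A candidate is \emph{$\ell$-central} if
it lies in neither set. A candidate with anchor $c$ is \emph{$\ell$-bad} if
$\bigl|\est_\ell(c,B)-|B|/m\bigr|\ge\varepsilon$ for some
$B\in\{\Lo_{\ell-1},\Lo_\ell,\Hi_{\ell-1},\Hi_\ell\}$. These four sets do not
depend on the candidate. By Proposition~\ref{prop:var} and Markov's
inequality, the number of $\ell$-bad candidates is therefore at most
\begin{equation}\label{eq:bad}
2m\cdot4\cdot\frac{4d^2}{\varepsilon^2 4^\ell}\le\frac{2^{15}d^4m}{4^\ell}.
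\end{equation}

\begin{proposition}\label{prop:test}
Let $x$ be a candidate that is not $\ell$-bad.
\textup{(i)} If $x$ is $(\ell-1)$-central, then it passes the test of level
$\ell$.
\textup{(ii)} If $x$ passes the test of level $\ell$, then it is
$\ell$-central.
\end{proposition}
\begin{proof}
The estimate is monotone in $B$. In (i), the two sets in the test contain
$\Lo_{\ell-1}$ and $\Hi_{\ell-1}$, respectively. So both estimates exceed
$\rho_{\ell-1}/m-\varepsilon$. For (ii), suppose that $x\in\Lo_\ell$. Then
$\{y\in A:y\le x\}\subseteq\Lo_\ell$, so the first estimate is less than
$\rho_\ell/m+\varepsilon$, and $x$ fails. The case $x\in\Hi_\ell$ is
symmetric.
\end{proof}

\paragraph{The Traversal.}
Let $\ell_0$ and $\ell_1$ be the smallest integers with
$4^{\ell_0}\ge2^{17}d^4$ and $4^{\ell_1}>2^{15}d^4m$. Since $m\ge 8d$ and $n$
is large, $1\le\ell_0\le\ell_1\le d$. We store the position and the number of
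the current candidate, and the current level $\ell$. We begin with the first
candidate and $\ell=\ell_0$. In each step, we perform the test of level
$\ell$. There are three cases.

\textbf{Case 1:} \emph{The candidate passes, and $\ell<\ell_1$.}
We step forward to level $\ell+1$.

\textbf{Case 2:} \emph{The candidate fails.}
We step sideways: we scan the array for the next candidate and reset $\ell$ to
$\ell_0$.

\textbf{Case 3:} \emph{The candidate passes, and $\ell=\ell_1$.}
We report the candidate and stop.

At least $m/2$ candidates are $0$-central, and they are $\ell$-central for all
$\ell$. By~\eqref{eq:bad}, at most $m/4+m/16+\dots=m/3$ candidates are
$\ell$-bad for some $\ell\in\{\ell_0,\dots,\ell_1\}$. So, by
Proposition~\ref{prop:test}(i), some candidate passes all tests, and the
traversal reaches Case~3. By~\eqref{eq:bad}, no candidate is $\ell_1$-bad.
By Proposition~\ref{prop:test}(ii), the reported candidate is
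$\ell_1$-central, and hence it is a splitter.

\paragraph{Runtime Analysis.}
We charge $4^\ell$ units to a candidate whose last test has level $\ell$.
The sample sizes grow geometrically, so the tests take $O(d^{5/2}n/m)$ time
per unit. The candidates that fail at level $\ell_0$ are charged $O(d^4m)$
units in total, and so is the reported candidate.

Now consider a candidate that fails at a level $\ell>\ell_0$. It has passed
the test of level $\ell-1$. By Proposition~\ref{prop:test}, it must be
$(\ell-1)$-bad or $\ell$-bad. By~\eqref{eq:bad}, there are $O(d^4m/4^\ell)$
such candidates, so they are charged $O(d^4m)$ units. There are at most $d$
levels, and the sideways steps make up a single scan of the array. Thus, the
traversal takes $O(nd^{15/2})$ time. Together with Theorem~\ref{thm:decomp},
we find a splitter in $O(nd^8)$ time.

One more scan gives the rank of the splitter. If it is $k$, we are done.
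Otherwise, the splitter replaces one of the filters, which leaves at most
$15m/16$ active elements, and we start over in the same work-space. After
$O(d)$ repetitions, we have $m<8d$. Then we compute the rank of every active
element, in $O(nd)$ total time. We arrive at our first main result.

\begin{theorem}\label{thm:upper}
The $k$-th smallest of $n$ elements in a read-only array can be found by a
deterministic comparison-based algorithm in $O(n\log^9n)$ time with $O(1)$
words of work-space.\qed
\end{theorem}

\paragraph{Remark.}
Growing samples with slowly decreasing thresholds also appear in the
randomized method of Grossman and Moshkovitz~\cite{GM} for finding a biased
coin. In our setting there are no fresh coin tosses. Their role is played by
the count~\eqref{eq:bad}, which holds for every input.

\section{A Time-Space Lower Bound for the Median}\label{sec:lower}

Fix a comparison branching program with space $S$ that finds the median. We
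may assume that $S$ is an integer. Every position is a possible output, so
$S\ge\log n$. If $S>n^{1/250}$, the desired bound follows from the fact that
$n-1$ comparisons are always necessary. So let $S\le n^{1/250}$. The notation
of this section is independent of Sections~\ref{sec:decomp}
and~\ref{sec:select}.

We describe a randomized adversary that maintains a set of \emph{live}
positions. Their elements are consecutive in the sorted order, they include
the median, and no two of them have been compared. In a \emph{phase} of about
$n/16$ comparisons, the program touches at most half of them. The adversary
then uses the untouched ones to move the median into a new live set, which is
smaller by a factor of only $S^{O(1)}$. Steering the median with elements that
have not been seen is a classic idea~\cite{MP,BLP}. So is the union bound over
the states in which a short piece of the computation may
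start~\cite{BFKLT,Chan}.

The main problem is that the adversary reacts to the program. The input thus
comes to record information about the past computation, and the program might
use it as additional memory in order to locate live positions. Even a constant
speedup per phase would ruin the argument. The adversary prevents this in two
ways. It moves the median by giving a very slight bias to many elements, and
it keeps only a small random part of the elements that could have stayed live.

\subsection{The Adversary}

We use the parameters
\begin{gather*}
\eta=S^{-1},\qquad \gamma=S^{-3},\qquad \delta=S^{-11},\qquad p=S^{-19},
\qquad W=S^7,\qquad t=S^{15},\\
K=\frac1{\gamma p}=S^{22},\qquad h=(1-3\eta)K,\qquad r=ht,\qquad
J=\Bigl\lfloor\frac{\log n}{44\log S}\Bigr\rfloor .
\end{gather*}
The numbers $h$ and $r$ are integers. We have $J\ge5$ and $K^J\le\sqrt n$.
Since $S\ge\log n$, we also have $J\le S$ and $\eta J=o(1)$.

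\paragraph{Keys.}
The \emph{plain letters} are $0,1,\dots,W+1$. Among them, $1,\dots,W$ are the
\emph{middle letters}. Each middle letter $c$ has a \emph{starred} version
$c^*$. The letters are ordered by
\[
0<1<1^*<2<2^*<\dots<W<W^*<W+1.
\]
A \emph{key} is a sequence of zero or more starred letters, followed by one
plain letter. An assignment of keys to the positions defines an input: we
compare keys lexicographically and break ties by position.

For $|\theta|\le\delta$, let $D_\theta$ be the following distribution on plain
letters. Each middle letter has probability $p$, and
\[
D_\theta(0)=(1+\theta)\frac{1-Wp}2,\qquad
D_\theta(W+1)=(1-\theta)\frac{1-Wp}2.
\]

\paragraph{Phases.}
The phases are numbered $0,\dots,J-1$. Before phase $j$, there is a set $A_j$
of $m_j$ live positions. Their keys are not yet determined, but all of them
will begin with the same sequence $\pi_j$ of $j$ starred letters. Every other
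position is \emph{dead}. It has its final key, which has at most $j$ letters.
Thus, a dead position is either below all live positions or above all of
them. Let $\Delta_j$ be the number of those below minus the number of those
above. Initially, all positions are live and $\Delta_0=0$. The \emph{history}
$H_j$ consists of everything that happens before phase $j$. Phase $j$ has
three steps.

\textbf{Step 1: Running the program.}
Draw a letter from $D_0$ for each position in $A_j$, independently. Appending
these letters to $\pi_j$ gives a provisional input $X_j$. Continue the program
from its current state on $X_j$ for $\lfloor n/16\rfloor$ comparisons, or
until it halts. A position in $A_j$ is \emph{touched} if it takes part in one
of these comparisons. It is \emph{spoiled} if it has a middle letter and is
compared with another position in $A_j$ that has the same letter. The
\emph{transcript} consists of the comparisons and the letters of the touched
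positions.

\textbf{Step 2: Moving the median.}
Let $b$ be a middle letter with the fewest spoiled positions. Choose
$\theta\in[-\delta,\delta]$ as explained below, and redraw the letters of the
untouched positions in $A_j$ independently from $D_\theta$. The positions in
$A_j$ that now have the letter $b$ are the \emph{$b$-positions}.

\textbf{Step 3: Thinning.}
Each unspoiled $b$-position changes its letter to $b^*$, independently with
probability $\gamma$. The positions that do so form $A_{j+1}$, and
$\pi_{j+1}=\pi_jb^*$. Every other position in $A_j$ dies. Its key is $\pi_j$
followed by its letter.

In Step~2, we take the $\theta$ that minimizes the absolute value of the
conditional expectation of $\Delta_{j+1}$, given $H_j$ and the transcript.
Ties in the choice of $b$ and $\theta$ are broken by a fixed rule, so both are
determined by $H_j$ and the transcript.

The program sees only the letters of touched positions. Thus, given $H_j$ and
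the transcript, the untouched letters of Step~1 are still independent with
distribution $D_0$. We may also generate the outcome of Step~2 \emph{lazily}:
we draw a letter from $D_0$ when its position is first touched, and afterwards
we draw the remaining letters from $D_\theta$.

A \emph{final input} is obtained after phase $J-1$ as follows. We order the
dead positions by their keys, we insert $A_J$ as a contiguous block at the
place given by $\pi_J$, and we order $A_J$ in any way.

\begin{proposition}\label{prop:consistent}
Every final input agrees with the outcomes of all comparisons in all phases.
\end{proposition}
\begin{proof}
Consider a comparison in phase $j$. If it involves a position outside $A_j$,
its outcome is determined by the final keys of the dead positions and by
$\pi_j$. Otherwise, both positions are touched, so their letters are not
redrawn. If these letters differ, a star does not change their order. If they
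are equal, then they are not middle letters, or both positions are spoiled.
In either case, both positions die with the keys that they had in $X_j$.
\end{proof}

\subsection{Searching for Live Positions}

We first show that the keys inside a live set behave almost as if they were
independent. Define \emph{weights} by
$\nu(0)=\nu(W+1)=(1+\delta)(1-Wp)/2$, and by $\nu(c)=p$ and
$\nu(c^*)=\gamma p$ for each middle letter $c$. The weight $\nu(\kappa)$ of a
key $\kappa$ is the product of the weights of its letters. The total weight of
all keys is
\[
Z\le\frac{1+\delta}{1-W\gamma p}\le e^{2\delta}.
\]
For $j\le\ell<J$, the \emph{$j$-suffix} in $X_\ell$ of a position in $A_j$ is
its key in $X_\ell$ with the prefix $\pi_j$ removed. This is again a key.

\begin{proposition}\label{prop:weights}
Let $j\le\ell<J$. Fix $H_j$, a set $B\subseteq A_j$, and a key $\kappa_i$ for
each $i\in B$. The probability that every $i\in B$ has the $j$-suffix
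$\kappa_i$ in $X_\ell$ is at most $\prod_{i\in B}\nu(\kappa_i)$.
\end{proposition}
\begin{proof}
We use induction on $\ell-j$. For $\ell=j$, the suffixes are independent
letters from $D_0$, and $D_0(a)\le\nu(a)$ for every plain letter $a$.

Let $\ell>j$, and generate the letters of phase $j$ lazily. The order of the
draws is adaptive, but each position of $A_j$ is drawn exactly once. Given the
earlier draws, it receives the letter $a$ with probability at most $\nu(a)$.
By backward induction over the draws, the probability that the positions in
$B$ receive prescribed plain letters is at most the product of the weights of
these letters. In Step~3, each prescribed star contributes a further factor of
at most $\gamma$. Thus, the first letters of all suffixes are as required with
probability at most the product of their weights. If they are, the positions
$i\in B$ for which $\kappa_i$ has more letters lie in $A_{j+1}$. We condition
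on $H_{j+1}$ and apply the induction hypothesis to them.
\end{proof}

A \emph{run} is an execution of the program that starts in an arbitrary state.
When it compares the positions $i$ and $i'$, we say that it \emph{meets} first
$i$ and then $i'$. In all counts below, a position is counted only the first
time that it is met. The next proposition is the core of the proof. It says
that a run finds positions of $A_{j+1}$ among those of $A_j$ at a rate of at
most $t/r=1/h$, which is barely more than $1/K$.

\begin{proposition}\label{prop:rate}
Let $j<\ell<J$, and let $z$ be a state. Let $F$ be the event that the run from
$z$ on $X_\ell$ meets more than $t$ positions of $A_{j+1}$ among the first
\textup(up to\textup) $r$ positions of $A_j$ that it meets. Then
$\Pr[F]\le2^{-3S}$.
\end{proposition}
\begin{proof}
We fix $H_j$ throughout. The three steps, the transcript, $b$, and $\theta$
all refer to phase $j$.

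\textbf{Removing the later phases.}
Given $H_{j+1}$, all keys outside $A_{j+1}$ are known. We can recognize $F$ by
following the run and looking up the $(j+1)$-suffix of a position in $A_{j+1}$
when it is first met. At the moment when $F$ occurs, we have looked up $t$
suffixes. Hence, $F$ is a disjoint union of events, each of which prescribes
the suffixes of $t$ positions.

For every $i\in A_j$, draw a key $\kappa_i$ from the distribution $\nu/Z$,
independently of everything else. Let $X'$ be the input in which each
$i\in A_{j+1}$ has the key $\pi_{j+1}\kappa_i$ and all other positions have
their final keys. Let $F'$ be defined like $F$, with $X'$ in place of
$X_\ell$. We apply Proposition~\ref{prop:weights} to each event of the
disjoint union and average over $H_{j+1}$. This gives
\begin{equation}\label{eq:later}
\Pr[F]\le Z^t\Pr[F']\le\exp(2S^4)\Pr[F'].
\end{equation}

From now on, we also fix the keys $\kappa_i$, and we consider the run from $z$
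on $X'$. Let $R=(1+\eta)rp$, which is an integer. The positions of $A_{j+1}$
are the starred $b$-positions. So $F'$ implies one of the following events.
\begin{itemize}
\item[$F_1$:] More than $t$ of the first (up to) $R$ $b$-positions that are
met are starred.
\item[$F_2$:] Among the first (up to) $r$ positions of $A_j$ that are met,
there are at least $R$ $b$-positions, and at most $t$ of the first $R$ of
these are starred.
\end{itemize}

\textbf{Too many stars.}
Condition on Steps~1 and~2. The stars are then independent, and each has
probability at most $\gamma$. The course of the run does not depend on the
star of a position until this position is met. We have
$\gamma R=(1+\eta)(1-3\eta)t\le(1-2\eta)t$. The Chernoff bound with
$\mu=(1-2\eta)t$ yields
\begin{equation}\label{eq:F1}
\Pr[F_1]\le\exp\bigl(-\eta^2(1-2\eta)t/3\bigr)\le\exp(-S^{13}/4).
\end{equation}

\textbf{Too many $b$-positions.}
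In $F_2$ there are so few stars that we can afford to guess them. For a middle
letter $c$ and a set $G\subseteq\{1,\dots,R\}$ with $|G|\le t$, we define a
deterministic procedure $P_{c,G}$. Its input is an assignment of plain letters
to $A_j$. It simulates the program from $z$, and it reads the letter $a$ of a
position $i\in A_j$ when $i$ is first met. If $a=c$, and this is the $g$-th
letter $c$ that it reads, and $g\in G$, then it uses the key
$\pi_jc^*\kappa_i$ for $i$. Otherwise, it uses the key $\pi_ja$. The procedure
reads at most $r$ letters, and it \emph{accepts} as soon as it has read $R$
letters $c$. If $F_2$ holds, then for a suitable $G$, the procedure $P_{b,G}$
accepts the letters that result from Step~2.

Fix $c$ and $G$. For a transcript $\tau$, let $a_1(\tau)$ and $a_2(\tau)$ be
the conditional probabilities that $P_{c,G}$ accepts the letters of Step~1 and
of Step~2, respectively. Without the conditioning on $\tau$, the letters of
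Step~1 are independent with distribution $D_0$. So the Chernoff bound gives
\[
\E[a_1(\tau)]\le\exp(-\eta^2rp/3).
\]
Given $\tau$, the touched letters and $\theta$ are fixed. The untouched
letters are independent, with distribution $D_0$ in Step~1 and $D_\theta$ in
Step~2. Let $\Lambda$ be the product of the ratios $D_\theta(a)/D_0(a)$ over
the untouched letters $a$ that the procedure reads. Under $D_0$, each ratio
has second moment $Wp+(1-Wp)(1+\theta^2)\le1+\delta^2$, given the earlier
reads. There are at most $r$ reads, so $\Lambda$ has second moment at most
$(1+\delta^2)^r$. Furthermore, $a_2(\tau)$ is the expectation under $D_0$ of
$\Lambda$ times the indicator of acceptance. The Cauchy--Schwarz inequality
gives $a_2(\tau)\le(1+\delta^2)^{r/2}\sqrt{a_1(\tau)}$. By Jensen's
inequality,
\[
\E[a_2(\tau)]
\le\exp\Bigl(\frac{r\delta^2}2-\frac{\eta^2rp}6\Bigr)
=\exp\Bigl(-r\Bigl(\frac{S^{-21}}6-\frac{S^{-22}}2\Bigr)\Bigr)
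\le\exp(-S^{16}/10),
\]
because $r=(1-3\eta)S^{37}$. The number of pairs $(c,G)$ is at most
$W(R+1)^t=\exp(O(S^{15}\log S))$. Therefore,
$\Pr[F_2]\le\exp(-S^{16}/20)$. Together with~\eqref{eq:later}
and~\eqref{eq:F1}, this proves the claim.
\end{proof}

We now combine these rates over all earlier phases. A run on $X_\ell$ is
\emph{short} if it makes at most $L_\ell=\lfloor t/2\rfloor h^\ell$
comparisons.

\begin{proposition}\label{prop:short}
With probability $1-o(1)$, the following holds for every $\ell<J$ and every
short run on $X_\ell$.
\textup{(i)} The run meets at most $t$ positions of $A_\ell$.
\textup{(ii)} At most $6S$ of these positions have a middle letter in Step~1
of phase $\ell$ that is shared by another one of them.
\end{proposition}
\begin{proof}
There are at most $S^22^S$ triples $(j,\ell,z)$. So with probability $1-o(1)$,
none of the events of Proposition~\ref{prop:rate} occurs. In this case, fix
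$\ell$. We show by induction on $j\le\ell$ that a run on $X_\ell$ with at most
$L_j$ comparisons meets at most $t$ positions of $A_j$. For $j=0$, this holds
because $2L_0\le t$. A run with at most $L_{j+1}$ comparisons consists of at
most $h$ runs with at most $L_j$ comparisons each. It therefore meets at most
$ht=r$ positions of $A_j$, and hence at most $t$ positions of $A_{j+1}$. This
proves~(i).

For (ii), fix $H_\ell$ and a state $z$. Consider the first (up to) $t$
positions of $A_\ell$ that are met by the run from $z$ on $X_\ell$. Given the
earlier ones, each has a letter with distribution $D_0$. Since $tWp=S^3$, the
probability that $2S^3$ or more of them have middle letters is at most
$\exp(-S^3/3)$. Call a position a \emph{repeat} if it has a middle letter that
has already occurred in this sequence. As long as fewer than $2S^3$ middle
letters have occurred, the next position is a repeat with probability at most
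$2S^3p$. Thus, the probability of $3S$ such repeats is at most
$(t\cdot2S^3p)^{3S}=(2/S)^{3S}\le2^{-3S}$. The number of positions in~(ii) is
at most twice the number of repeats. A union bound over $\ell$ and $z$
completes the proof.
\end{proof}

\subsection{Keeping the Median Live}

It remains to check that the adversary can move the median far enough in each
phase.

\begin{proposition}\label{prop:invariant}
With probability $1-o(1)$, we have for all $j\le J$ that
\begin{equation}\label{eq:inv}
m_j\ge n\Bigl(\frac{1-2\eta}K\Bigr)^j
\qquad\text{and}\qquad
|\Delta_j|\le\frac{\delta m_j}{10}.
\end{equation}
\end{proposition}
\begin{proof}
For $j=0$, this is clear. Fix a history $H_j$ with $j<J$ that
satisfies~\eqref{eq:inv}. Since $\eta J=o(1)$, we have
$m_j\ge(1-o(1))n/K^j\ge\sqrt n/2$. Set $\sigma=m_j^{2/3}$. From
$S\le n^{1/250}$, we get $\sigma\le S^{-40}m_j$. Consider the following
statements about phase $j$.
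\begin{itemize}
\item[(a)] After Step~2, each middle letter occurs between $pm_j-\sigma$ and
$pm_j+\sigma$ times.
\item[(b)] The numbers of touched positions with letter $0$ and with letter
$W+1$ differ by at most $\sigma$.
\item[(c)] The size $m_{j+1}$ is within $\sigma$ of $\gamma$ times the number
of unspoiled $b$-positions.
\item[(d)] The value $\Delta_{j+1}$ is within $\sigma$ of its conditional
expectation given the transcript.
\end{itemize}
Azuma's inequality applies to each of them. For (a) and (b), generate the
letters lazily. Every draw gives a fixed middle letter with probability
exactly $p$, and a draw for a touched position gives $0$ and $W+1$ with equal
probability. For (c), condition on Steps~1 and~2. For (d), note that given the
transcript, the positions of $A_j$ contribute independent values from
$\{-1,0,1\}$ to $\Delta_{j+1}-\Delta_j$. Summed over all phases, the failure
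probabilities are $JW\exp(-\Omega(n^{1/6}))=o(1)$. It thus suffices to
derive~\eqref{eq:inv} for $j+1$ from (a)--(d) and the conclusion of
Proposition~\ref{prop:short}.

We have $L_j=(1-o(1))tK^j/2$. So Step~1 can be divided into at most
\[
\frac n{16L_j}+1\le(1+o(1))\frac{m_j}{8t}+1\le\frac{m_j}{2t}
\]
short runs. By Proposition~\ref{prop:short}, at most $m_j/2$ positions are
touched, and at most $3Sm_j/t$ are spoiled. By the choice of $b$, the number
of spoiled $b$-positions is at most $3Sm_j/(tW)=3S^{-2}pm_j\le\eta pm_j$. Now
(a) and (c) give
\[
m_{j+1}\ge\gamma\bigl((1-\eta)pm_j-\sigma\bigr)-\sigma\ge(1-2\eta)m_j/K .
\]

Let $U\ge m_j/2$ be the number of untouched positions in $A_j$. Let
$\varphi(\theta)$ be the conditional expectation of $\Delta_{j+1}$ given the
transcript, if the bias $\theta$ is used. The letter $0$ contributes $+1$, the
letter $W+1$ contributes $-1$, and the probabilities of the middle letters do
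not depend on $\theta$. Hence,
\[
\varphi(\theta)=\varphi(0)+\theta\,U(1-Wp).
\]
To bound $\varphi(0)$, we consider the dead positions, the touched positions
with letter $0$ or $W+1$, the touched positions with a middle letter, and the
untouched positions, in this order. By~\eqref{eq:inv}, (b), (a), and
$Wp=\delta/S$, we get
\[
|\varphi(0)|\le\frac{\delta m_j}{10}+\sigma+W(pm_j+\sigma)+UWp
\le\frac{\delta m_j}5 .
\]
The slope of $\varphi$ is at least $m_j/3$. So $\varphi$ has a zero in
$[-\delta,\delta]$, and the adversary chooses it. Finally, (d) gives
$|\Delta_{j+1}|\le\sigma\le S^{-40}m_j\le\delta m_{j+1}/10$.
\end{proof}

Fix an outcome of the random choices for which~\eqref{eq:inv} holds with
$j=J$. Then $m_J\ge\sqrt n/2$. On either side of $A_J$, there are at most
$(n-m_J+|\Delta_J|)/2<n/2-1$ dead positions. So the median of every final
input lies in $A_J$, and by choosing the order of $A_J$, we can put it in any
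position of $A_J$. By Proposition~\ref{prop:consistent}, the comparisons made
during the phases are the first comparisons of the program on each of these
inputs. As the inputs require different outputs, the program cannot have
halted. It has therefore made $J\lfloor n/16\rfloor$ comparisons, which gives
our second main result.

\begin{theorem}\label{thm:lower}
Every deterministic comparison branching program with space $S$ that finds the
median of $n$ elements makes $\Omega(n\log n/\log S)$ comparisons in the worst
case. The same holds for every deterministic comparison-based algorithm with
random access to a read-only input and $S\ge\log n$ bits of work-space.\qed
\end{theorem}

If $S\le n^{1/\log^*n}$, then $\log n/\log S\ge\log^*n$, so the second term of
the upper bound~\eqref{eq:known} dominates. We conclude the following.

\begin{corollary}
For $\log^3n\le S\le n^{1/\log^*n}$, the deterministic comparison-based time
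complexity of finding the median in a read-only array with $\Theta(S)$ bits of
work-space is $\Theta(n\log n/\log S)$.\qed
\end{corollary}

\section{Open Problems}

With constant work-space, the complexity of the median now lies between
$\Omega(n\log n/\log\log n)$ and $O(n\log^9n)$. We have not tried to optimize
the exponent. Can a splitter be found in linear time? This would give
$O(n\log n)$. It is also conceivable that $\Omega(n\log n)$ is necessary with
$O(1)$ words. Our adversary loses a factor of $S^{O(1)}$ in each phase, so it
does not distinguish $O(\log n)$ bits from $\log^3n$ bits.

For $S>n^{1/\log^*n}$, the term $n\log^*(n/S)$ in~\eqref{eq:known} is still
unexplained. In particular, we do not know whether the median can be found
deterministically in linear time with $n^{0.99}$ bits.

Finally, our adversary relies on the fact that a comparison reveals only the
order of two elements. Does Theorem~\ref{thm:lower} extend to algorithms that
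may inspect the values? Beame et al.~\cite{BLP} explain why the known methods
for general branching programs do not apply to the median.

\end{document}
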